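\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\pb}{\overline{\mathfrak{p}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\sbar}{\overline{\sigma}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\hh}{\widehat{\mathrm{H}}}
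\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ang}{ang}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The trivial zero conjecture for Bianchi modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Bianchi newform and $\p$ a prime exactly dividing its level. Venkat and Williams attached local Galois cohomology classes to the Stark--Heegner cycles of $f$, subject to their \emph{trivial zero conjecture}: the $\cL$-invariants defined by $\p$-adic integration should be those of Fontaine and Mazur. We prove this conjecture in every weight, at split and inert primes, for each embedding separately, and with no hypothesis on the residual representation. In weights greater than two we also show that the Galois representation is not crystalline at $\p$, so their construction becomes unconditional. The proof deforms a critical Eisenstein point on $\mathrm{U}(2,2)$, and finds both $\cL$-invariants in a blow-up of the resulting family.
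\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An elliptic curve $E/\Q$ with split multiplicative reduction at $p$ has two $p$-adic periods. One is Tate's, and can be read off from the Galois representation of $E$. The other was defined by Darmon \cite{Dar01} using modular symbols on the Bruhat--Tits tree. His Stark--Heegner points lie on $E$ only because the two periods are commensurable, a fact that rests on the theorem of Greenberg and Stevens \cite{GS93}. In higher weight the periods give way to \emph{$\cL$-invariants}, whose equality plays the same part in the work of Rotger and Seveso \cite{RS12}.

Venkat and Williams \cite{VW21} carried this theory over to Bianchi modular forms. There the equality of $\cL$-invariants is a conjecture, and their Galois cohomology classes are defined only if it holds. The method of Greenberg and Stevens does not apply directly: the Bianchi eigenvariety is a curve over a two-dimensional weight space, its direction is unknown, and its classical points need not be dense. In this paper we prove the conjecture by using a family on a unitary group instead.

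\subsection{Set-up}\label{sec:setup}
Let $F$ be an imaginary quadratic field of any class number, $p$ a prime unramified in $F$, and $\p\mid p$ a prime of norm $q=p^d$. Let $f\in S_{k,k}(U_0(\mathcal N))$ be a cuspidal newform with trivial central character and even weight $k\geq0$; the case $k=0$ is `weight two'. Write $\pi$ for the automorphic representation generated by $f$. We assume that
\begin{itemize}
\item $\p$ exactly divides $\mathcal N$;
\item if $p=\p\pb$ splits, then $\pi_{\pb}$ is not supercuspidal.
\end{itemize}
Both conditions hold in \cite{VW21}, where $\mathcal N$ is square-free. Let $L/\Q_p$ be a large finite extension, and normalise the logarithm by $\log_p(p)=0$.

For each $\sigma:F_\p\hookrightarrow L$, the double integrals of \cite{BW19} give an invariant $\cL_\p^\sigma$ \cite[Cor.~3.17]{VW21}, recalled in \S\ref{sec:double}. On the Galois side, let $V_p(f)$ be the representation of $G_F$ attached to $f$. It is semistable at $\p$ by a theorem of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW}. That theorem does not decide whether the monodromy operator $N$ on $\mathbb D_f=D_{\mathrm{st}}(V_p(f)|_{G_{F_\p}})$ is non-zero. When it is, the Hodge filtration defines the Fontaine--Mazur invariants $\cL_\FM^\sigma$.

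\subsection{Equality of $\cL$-invariants}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $f$ be as in \S\ref{sec:setup}.
\begin{itemize}
\item[(i)] If $k>0$, then $N\neq0$. If $k=0$, then either $N\ne0$ or $V_p(f)|_{G_{F_\p}}$ is a direct sum of two characters.
\item[(ii)] If $N\neq0$, then $\cL_\p^\sigma=\cL_\FM^\sigma$ for every $\sigma:F_\p\hookrightarrow L$.
\end{itemize}
\end{theorem}

Part (ii) is the whole of the trivial zero conjecture \cite[Conj.~4.2]{VW21}, whose statement presupposes that $N\neq0$. Together with (i), it removes the conjectural hypotheses from \cite[Thm.~4.5]{VW21}, on which the construction of Stark--Heegner classes depends. Let $\mathbf D_f$ be the monodromy module built there from $\p$-adic integration.

\begin{corollary}\label{cor:main}
Suppose that $k>0$, or that $k=0$ and $V_p(f)|_{G_{F_\p}}$ is indecomposable.
\begin{itemize}
\item[(i)] There is an isomorphism $\mathbf D_f\cong\mathbb D_f$ of filtered $(\varphi,N)$-modules. In particular, the local Galois cohomology classes attached to Stark--Heegner cycles in \cite[\S6]{VW21} are defined unconditionally.
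\item[(ii)] The $\cL$-invariant in the exceptional zero formula of \cite{BW19} is $\sum_\sigma\cL^\sigma_\FM$.
\end{itemize}
\end{corollary}

\subsection{Outline of the proof}
The argument has an automorphic part and a Galois part.

\subsubsection{A family on $\mathrm U(2,2)$}
Principal series of $\GL_2(F_\p)$ near the Steinberg point depend on a weight $t$ and an unramified parameter $b$. After the blow-up $b=tu$ they can be modified so that the fibre at $t=0$ is Breuil's representation with $\cL$-invariant $u$. This fibre detects $f$ when $u=\cL_\p^\sigma$ (\S\ref{sec:families}).

We induce the modified family to $\mathrm U(2,2)$, at a carefully chosen non-dominant weight. The form $f$ then appears in degree $2$ of the homology of the boundary, at an isolated point of the parameter space (\S\ref{sec:boundary}). The vanishing theorem of \cite{AHTW} and a depth argument show that this is possible only if a two-dimensional cuspidal family passes through that point (\S\ref{sec:interior}).

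\subsubsection{The Hodge filtration}
The same blow-up carries a family of rank two $(\varphi,\Gamma)$-modules whose special fibre has $\cL$-invariant $\cL_\p^\sigma$. At classical points of the cuspidal family, linear algebra gives a non-zero map from such a module to the four-dimensional Galois representation. A non-zero map still exists in the limit, and this proves the theorem (\S\ref{sec:galois}).

\subsection{Remarks on what is not proved}
For $k=0$ we do not rule out that $V_p(f)$ splits at $\p$. This cannot happen if $V_p(f)$ occurs in the cohomology of an abelian variety, by purity, and Yang \cite{Yan24} excludes it for $p\ge5$ under hypotheses on the residual image. Our results are local at $\p$; we prove nothing about the global rationality of Stark--Heegner classes \cite[Conj.~6.8]{VW21}.

\subsection{Comparison to relevant literature}
For base-change forms, Theorem~\ref{thm:main}(ii) is \cite[Lem.~4.4]{VW21}. Gehrmann--Rosso \cite{GR22} and Gehrmann--Pati \cite{GP21} compare the two kinds of $\cL$-invariant over totally real fields, and \cite{GR22} also studies the automorphic invariant of weight two Bianchi forms. Barrera Salazar, Graham and Williams \cite{BGW25,BGW26} treat ordinary representations of $\GL_n/\Q$, under hypotheses on the residual representation and on the eigenvariety; the Bianchi case is recorded as open in \cite{BGW25}. Note that $f$ is not ordinary at $\p$ when $k>0$.

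Several ideas below are borrowed. The use of the boundary of $\mathrm U(n,n)$ comes from \cite{HLTT,Sch15,ACC}, and was extended to eigenvarieties by McDonald \cite{McD25}. Critical Eisenstein series on unitary groups were deformed by Skinner and Urban \cite{SU06}. The link between Breuil's representations \cite{Bre04} and deformations of principal series is as in \cite{GR22}, and its Galois counterpart is due to Colmez \cite{Col10}; for the blow-up on the Galois side, see \cite{CGY}. The depth argument is of the kind used in Newton's appendix to \cite{Han17}, and the passage to the limit follows \cite{Kis03,KPX}.

\section{Preliminaries and $p$-arithmetic homology}

\subsection{Notation}
Fix $\overline\Q_p\cong\mathbb C$ and an embedding $\sigma:F_\p\hookrightarrow L$. We regard $\sigma$ as a map on $F_p=F\otimes\Q_p$, and write $\sbar$ for its composite with complex conjugation $c$. Put $\log_\sigma=\log_p\circ\,\sigma$, $\log_{\sbar}=\log_p\circ\,\sbar$ and $\ord=\ord_\p$. Uniformisers correspond to geometric Frobenius elements, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. The smooth part of a locally algebraic character $\theta$ is written $\theta^\sm$. Fix a homomorphism
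\[
\ang:\overline\Q_p^\times\longrightarrow\overline{\mathbb F}_p^\times
\]
that extends reduction on units and has $\ang(p)=1$. Finally, put $m=k+2$.

\subsection{The Galois representation of $f$}
Write $\pi_\p=\St\otimes\omega$ with $\omega$ unramified and $\omega^2=1$, and let $\rho=V_p(f)(k/2)$. By \cite[Thm.~1.2.1]{AHTW}, at each prime above $p$ the representation $\rho$ is de Rham with Hodge--Tate weights $\{-k/2,k/2+1\}$, and its Weil--Deligne representation agrees up to semisimplification with that of $\pi$. So $\rho$ is semistable at $\p$, and $\varphi^d$ has eigenvalues $\omega(p)$ and $q\omega(p)$. Let $D_1$ and $D_2$ be the corresponding eigenspaces. The \emph{Hodge line} at an embedding is the one-dimensional step of the filtration there.

\begin{lemma}\label{lem:rho}
\begin{itemize}
\item[(i)] There is no embedding at which $D_1$ is the Hodge line.
\item[(ii)] If $N=0$ and $D_2$ is the Hodge line at every embedding, then $k=0$ and $\rho|_{G_{F_\p}}$ is a sum of two characters.
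\item[(iii)] The Zariski closure of $\rho(G_F)$ contains $\mathrm{SL}_2$.
\end{itemize}
\end{lemma}
\begin{proof}
The subobject $D_1$ has Newton number $0$. Were it a Hodge line, its Hodge number would be at least $k/2+1-(d-1)k/2>0$, contradicting admissibility. In (ii), $D_2$ is a subobject with Newton number $d$ and Hodge number $d(k/2+1)$. So $k=0$, and then $D_1$ and $D_2$ are both admissible. For (iii), $\rho$ is irreducible \cite{BH07} and has distinct Hodge--Tate weights. It is not induced, since a dihedral $\pi$ has no Steinberg component.
\end{proof}

\subsection{The unitary group}
Let $G/\Q$ be the unitary group of the skew-hermitian form $\mathrm{antidiag}(1,1,-1,-1)$ on $F^4$. Let $B$ be its \emph{lower} triangular Borel subgroup and $T$ its diagonal torus. Let $P=MU$ and $P'$ be the Siegel and Klingen parabolics containing $B$, let $\overline U$ be opposite to $U$, and let $\fu=\mathrm{Lie}(U)\otimes L$. The upper left block identifies $M$ with $\mathrm{Res}_{F/\Q}\GL_2$. A subscript $p$ denotes $\Q_p$-points. Let $e$ be the split rank of $G_p$, so that $e=2$ if $p$ is inert and $e=4$ if $p$ splits. Put
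\[
z=\mathrm{diag}(p,p,p^{-1},p^{-1}).
\]
This element is central in $M(\Q)$ and acts on $\fu$ by $p^{-2}$.

The embedding $\sigma$ gives $G_L=\GL_4$ and $M_L=\GL_2\times\GL_2$, the two factors belonging to $\sigma$ and $\sbar$. Characters of $T_p=(F_p^\times)^2$ are pairs, and the weight $\lambda\in\Z^4$ is the pair $(\sigma^{\lambda_1}\sbar^{-\lambda_4},\sigma^{\lambda_2}\sbar^{-\lambda_3})$. With $\varrho=(3,2,1,0)$, put
\[
w\cdot\lambda=w(\lambda+\varrho)-\varrho,\qquad \lambda^\dagger=(12)\cdot\lambda,\qquad j(\lambda)=\lambda_1-\lambda_2,\qquad \bar\jmath(\lambda)=\lambda_3-\lambda_4.
\]
Inductions are unnormalised, and are locally analytic unless we call them smooth. We write $\Ind^G\theta$ and $\Ind^M\theta$ for the principal series of $G_p$ and $M_p$. Let $T^+\subset T_p$ be the monoid that contracts the integral upper unipotent subgroup.

\subsection{Homology}
Fix a finite set $S$ of primes, containing $p$ and those ramified in $F$, and a neat principal congruence subgroup $K^p\subset G(\A_f^p)$ of level supported on $S$. Let $\TT$ be the spherical Hecke algebra over $L$ at the split primes outside $S$. For a representation $X$ of $G_p$ and $Q\in\{G,P,P',B\}$, put
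\[
\cC_Q(X)=\Z[G(\A_f^p)/K^p]\otimes^{\mathbf L}_{Q(\Q)}X.
\]
Let $\cC^\partial$ be the cone of $\cC_B\to\cC_P\oplus\cC_{P'}$, and $\cC^\BM$ the cone of $\cC^\partial\to\cC_G$. Their homology groups, and the groups $\h_i$ of $\cC_G$, sit in a $\TT$-equivariant exact sequence
\begin{equation}\label{eq:les}
\cdots\to\h^\BM_{i+1}(X)\to\h_i^\partial(X)\to\h_i(X)\to\h_i^\BM(X)\to\cdots.
\end{equation}
If $X$ is compactly induced from a compact open subgroup $J$, this is the usual sequence for the Borel--Serre compactification of the $8$-dimensional locally symmetric space of level $K^pJ$. We define $\h_*(M,Y)$ in the same way as $\h_*$, for a representation $Y$ of $M_p$ and a neat tame level for $M$.

\begin{proposition}\label{prop:finite}
Let $\theta$ be a continuous character of $T_p$ with values in an affinoid algebra $\Lambda$, and let $\h$ be one of $\h_*$, $\h_*^\partial$, $\h_*^\BM$.
\begin{itemize}
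\item[(i)] The $\Lambda$-module $\h(\Ind^G\theta)$ is finitely generated.
\item[(ii)] If $\Lambda$ is a field and $\h(\Ind^G\theta)\neq0$, then $|\theta(h)|\le1$ for all $h\in T^+$. An affinoid set of characters contains only finitely many such $\theta$ with a given restriction to $T(\Z_p)$.
\end{itemize}
The same holds for $\h_*(M,\Ind^M\theta)$, with the corresponding monoid.
\end{proposition}
\begin{proof}
This follows from the resolution of Kohlhaase and Schraen \cite{KS12}; compare \cite{Tar22}. Let $J$ be the upper triangular Iwahori subgroup. Let $\mathcal A\subset\Ind^G\theta$ be the Banach module of sections that are supported on $B_pJ$ and analytic of a fixed small radius. The usual Hecke operators $[h]$, for $h\in T^+$, act on the compact induction of $\mathcal A$. They depend only on $\theta|_{T(\Z_p)}$ and have norm at most $1$.

Inverting them gives the space of compactly supported locally analytic functions on $U_{B,p}\backslash G_p$ that transform by $\theta$ under $T(\Z_p)$, where $U_B$ is the unipotent radical of $B$. As a module for $T_p/T(\Z_p)\cong\Z^e$, this is induced from the trivial group. So if $h_1,\dots,h_e\in T^+$ give a basis of $\Z^e$, the Koszul complex of the operators $[h_i]-\theta(h_i)$ resolves $\Ind^G\theta$. Take $h_1$ strictly contracting. Then $[h_1]$ is compact on the finite Borel--Serre chain complexes with coefficients in $\mathcal A$, and Riesz theory gives both assertions.
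\end{proof}

\subsection{A vanishing theorem}
Fix a split prime $\ell\notin S$, and let $\Delta\in\TT$ be the operator at $\ell$ with Satake transform $\prod_{i\neq j}(X_iX_j^{-1}-\ell)$.

\begin{theorem}[{\cite[\S2.2]{AHTW}}]\label{thm:ahtw}
There are positive integers $C$ and $C'$ such that $C\Delta^{C'}$ kills the cohomology in degrees less than $4$ of the locally symmetric space of level $K^pJ$, with coefficients in $\mathcal O_L/p^r$, for all $r$ and all small compact open $J\subset G_p$.
\end{theorem}

The theorem is stated there for the similitude group. Our space is a union of connected components of that Shimura variety, compatibly with $\Delta$.

\begin{corollary}\label{cor:vanishing}
For any locally analytic representation $X$ of $G_p$, the operator $\Delta$ is nilpotent on $\h_i(X)$ for $i<4$ and on $\h_i^\BM(X)$ for $i>4+e$.
\end{corollary}
\begin{proof}
By duality, $C\Delta^{C'}$ kills the completed homology $\widetilde\h_i$ for $i<4$. For compact open $J$, regard $X$ as a $\Z_p[[J]]$-module. Homology and cohomology at level $K^pJ$ with coefficients in $X$ are the abutments of spectral sequences starting from $\mathrm{Tor}_*(\widetilde\h_*,X)$ and $\mathrm{Ext}^*(\widetilde\h_*,X)$. So $\Delta$ is nilpotent on both in degrees less than $4$, and hence on Borel--Moore homology in degrees greater than $4$. The extended building of $G_p$ gives a resolution of $X$, of length $e$, by modules compactly induced from such $J$.
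\end{proof}

\section{The $\cL$-invariant in families}\label{sec:families}

\subsection{A twist and a weight}\label{sec:twist}
Choose smooth characters $\chi_1,\chi_2$ of $F_p^\times$, both equal to $\omega$ on $F_\p^\times$. If $p$ splits, choose them so that $\pi_{\pb}$ is a quotient of the smooth induction of $(\chi_1,\chi_2)$ at $\pb$. Then $\chi_1\chi_2=1$. Choose also a continuous character
\[
\nu:F^\times\backslash\A_{F,f}^\times\to L^\times,\qquad \nu|_{(\mathcal O_F\otimes\Z_p)^\times}=\sigma^{-3k/2-2}\,\sbar^{\,k/2-2}.
\]
Let $\nu_p=\nu|_{F_p^\times}$ and $\zeta=\nu_p(p)^2$, which is a root of unity. Put
\[
\mu=(0,\,-2k-2,\,1-k,\,1-k),\qquad \mu_f=(-k-2,\,-2k-2,\,2,\,2-k),
\]
and let $\delta^0$ be the character of $T_p$ with weight $\mu$ and smooth part $(\chi_1\nu_p^\sm,\chi_2\nu_p^\sm)$. Note that $\mu_f+\varrho$ is a permutation of $\mu+\varrho$, that $j(\mu_f)=\bar\jmath(\mu_f)=k$, and that
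\begin{equation}\label{eq:z}
\delta^0(z)=p^{2m}\zeta.
\end{equation}
We require the following:
\begin{itemize}
\item[(a)] $\ang\delta^0(\alpha^\vee(p))\neq\pm1$ for each relative root $\alpha$ of $G_p$ in $U$;
\item[(b)] $\ang\zeta\neq\pm1$, and $\ang\delta^0(z')\neq\ang\zeta^{\pm1}$ for each Weyl conjugate $z'\neq z^{\pm1}$ of $z$ in $T_p$.
\end{itemize}
To arrange this, multiply $\nu$ by $\xi\circ\mathrm{Norm}$ for a suitable Dirichlet character $\xi$ of conductor prime to $p$. This multiplies $\zeta$ and each $\delta^0(\alpha^\vee(p))$ by a non-zero power of $\xi(p)$, and does not change $\delta^0(z')$. From now on $S$ is large enough, and $K^p$ small enough, that $\pi\otimes\nu$ has vectors of tame level $K^p\cap M(\A_f^p)$.

Let $\m_\pi$ be the maximal ideal attached to $\pi\otimes\nu$ in the Hecke algebra of $M$. Let $\m\subset\TT$ be its pullback under the unnormalised Satake transform. The Galois representation attached to $\m$ is
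\[
r_0=\rho\nu\oplus(\rho\nu)^{c,\vee}\epsilon^{-3},
\]
and $\rho\nu$ has Hodge--Tate weights $\{k+2,2k+3\}$ at $\sigma$. The two summands have motivic weights $k+5$ and $1-k$, which differ by at least $4$. By Jacquet--Shalika, the Satake parameters of $\pi$ above $\ell$ have absolute value strictly between $\ell^{-1/2}$ and $\ell^{1/2}$. Hence $\Delta\notin\m$.

\subsection{Families of representations}\label{sec:modules}
Let $A$ be the ring of functions on a small closed polydisc about the origin, with the $e+2$ coordinates $t,s,b,a_1,\dots,a_{e-1}$. Define $\delta=(\delta_1,\delta_2):T_p\to A^\times$ by
\begin{align*}
\delta_1&=\delta_1^0\exp(s\log_{\sbar}+a_1\ord+a_2\ord_{\pb}),\\
\delta_2&=\delta_2^0\exp(s\log_{\sbar}+a_1\ord+a_3\ord_{\pb}-t\log_\sigma+b\ord),
\end{align*}
omitting $a_2$ and $a_3$ if $p$ is inert. The weight of $\delta$ is $\mu-(0,t,s,s)$. We shrink polydiscs freely. In particular, $|\delta(h)|$ and $\ang\delta(h)$ are constant for each $h\in T_p$. For $\lambda\in\Z^4$, let $\delta[\lambda]$ be the product of $\delta$ and the algebraic character $\lambda-\mu$.

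If $\bar\jmath(\lambda)\ge0$, define $I_\lambda$ by the exact sequence
\begin{equation}\label{eq:I}
0\to I_\lambda\to\Ind^M\delta[\lambda]\to\Ind^M\delta[(34)\cdot\lambda]\to0,
\end{equation}
where the surjection differentiates $\bar\jmath(\lambda)+1$ times in the $\sbar$-variable.

Suppose also that $j(\lambda)\geq0$, and put $A_1=A/(t,b)$. Let $\one_\lambda\subset I_\lambda\otimes A_1$ be the submodule of sections that are polynomial along $\mathbb P^1(F_\p)$, and let $\Sigma_\lambda$ be the quotient. Let $E$ be the smooth principal series of $\mathrm{PGL}_2(F_\p)$ induced from the modulus character; it is the non-split extension of the trivial representation by $\St$. Put $\St_\lambda=\St\otimes\one_\lambda$ and $E_\lambda=E\otimes\one_\lambda$.

For $\psi$ in the span of $\log_\sigma$ and $\ord$, there is an extension
\begin{equation}\label{eq:W}
0\to\Sigma_\lambda\to W_\lambda(\psi)\to\one_\lambda\to0,
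\end{equation}
due to Breuil \cite{Bre04}, whose class is linear in $\psi$. To describe it, suppress the twist and the tensor factor belonging to $\sbar$. Its elements are then pairs $(\Phi,\phi)$, where $\Phi$ is a homogeneous polynomial of degree $j(\lambda)$ in $\sigma(v)$, for $v\in F_\p^2\setminus\{0\}$, and $\phi$ is a locally $\sigma$-analytic function, taken modulo such polynomials, with
\[
\phi(av)=\sigma(a)^{j(\lambda)}\big(\phi(v)+\psi(a)\Phi(v)\big).
\]
Differentiation in the $\sigma$-variable gives exact sequences
\begin{equation}\label{eq:comp}
0\to\St_\lambda\to\Sigma_\lambda\to I_{\lambda^\dagger}\otimes A_1\to0,\qquad 0\to E_\lambda\to W_\lambda(\ord)\to I_{\lambda^\dagger}\otimes A_1\to0.
\end{equation}

\begin{definition}
Put $u_0=\cL_\p^\sigma$. Let $R$ be the ring of functions on a small polydisc with coordinates $t,s,u-u_0,a_1,\dots,a_{e-1}$, and map $A$ to $R$ by $b\mapsto tu$. Let $\cI_\lambda\subset I_\lambda\widehat\otimes R$ be the submodule of sections that lie in $\one_\lambda\otimes R/t$ modulo $t$.
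\end{definition}

Put $\psi_u=\log_\sigma-u\ord$. Over $R$, the sections of $I_\lambda$ are homogeneous of degree $\sigma^{j(\lambda)}\exp(t\psi_u)$. Writing an element of $\cI_\lambda$ as $\Phi+t\phi$, we obtain
\begin{equation}\label{eq:blowup}
0\to I_\lambda\widehat\otimes R\xrightarrow{\ t\ }\cI_\lambda\to\one_\lambda\otimes R/t\to0,\qquad \cI_\lambda/t\cI_\lambda\cong W_\lambda(\psi_u).
\end{equation}
All these sequences remain exact after induction from $P_p$ to $G_p$. The next lemma reduces many questions to full principal series.

\begin{lemma}\label{lem:devissage}
Let $H_*$ be a homological functor that vanishes outside a finite range of degrees, and let $\mathcal S$ be a Serre class. Suppose that $H_*(\Ind^M\theta)\in\mathcal S$ whenever $\theta$ is $\delta[w\cdot\lambda]$, for $w$ in the Weyl group of $M_L$, or its product with the modulus character of $\GL_2(F_\p)$, taken over the relevant base rings. Then $H_*$ sends each of the modules above into $\mathcal S$.
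\end{lemma}
\begin{proof}
The modules $I_\lambda$, $I_{\lambda^\dagger}$ and $E_\lambda$ have finite resolutions by these principal series. So does the locally algebraic part of $I_\lambda\otimes A_1$. The latter is an extension of $\St_\lambda$ by $\one_\lambda$, whilst $E_\lambda$ is an extension in the other order. Hence, modulo $\mathcal S$,
\[
H_{i+2}(\one_\lambda)\cong H_{i+1}(\St_\lambda)\cong H_i(\one_\lambda).
\]
By boundedness these groups lie in $\mathcal S$. Now use \eqref{eq:W}--\eqref{eq:blowup}.
\end{proof}

In particular, the homology groups of these modules and of their inductions to $G_p$ are finitely generated over the base. The modules are flat over the base, so the complexes are perfect and commute with derived specialisation. A hat will denote completion at the origin and at $\m$ (for $G$) or $\m_\pi$ (for $M$). By Nakayama's lemma, the vanishing of a completed complex can be checked on the fibre at the origin.

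\subsection{Double integrals}\label{sec:double}
Take $\lambda=\mu_f$, specialise at the origin, and remove the twist by $\nu$ and the smooth factor at $\pb$. Then \eqref{eq:W} becomes an extension $W(\psi)$ of $V_{k,k}\otimes\omega$ by a representation $\Sigma$, where $V_{k,k}=\Sym^k\otimes\Sym^k$. The distribution-valued modular symbol of \cite[\S3.3]{VW21} gives a class $\kappa_f$ in the degree one $\p$-arithmetic cohomology of $\Sigma^\vee$. Its restriction to locally polynomial functions is the non-zero class attached to $f$.

Let $c_\psi$ be the connecting map for $W(\psi)^\vee$. A point $\tau$ of the unramified upper half-plane gives a linear section $\Phi\mapsto(\Phi,\psi(x-\tau y)\Phi)$ of $W(\psi)$. Modulo polynomials, the resulting cocycle is
\[
\gamma\longmapsto\psi\Big(\frac{x-(\gamma\tau)y}{x-\tau y}\Big)\Phi(x,y).
\]
This is the integrand of the double integrals in \cite[Def.~3.10]{VW21}. Thus the definition of $\cL_\p^\sigma$ in \cite[Cor.~3.17]{VW21} reads
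\begin{equation}\label{eq:defL}
c_{\log_\sigma}(\kappa_f)=\cL_\p^\sigma\cdot c_{\ord}(\kappa_f),\qquad c_{\ord}(\kappa_f)\neq0.
\end{equation}
For general class number and level, \eqref{eq:defL} is the definition; see \cite{GP21}.

\subsection{Bianchi homology}
Call $\lambda$ \emph{balanced} if $\lambda_1+\lambda_2=-3k-4$ and $\lambda_3+\lambda_4=4-k$. Write $j=j(\lambda)$ and $\bar\jmath=\bar\jmath(\lambda)$. At the origin, $\delta[\lambda]$ is then the product of $\nu_p\circ\det$, the character $(\chi_1,\chi_2)$, and the weight $\frac12(j,-j,\bar\jmath,-\bar\jmath)$.

\begin{proposition}\label{prop:bianchi}
Let $\lambda$ be balanced, with $j\geq k\geq\bar\jmath\geq0$.
\begin{itemize}
\item[(i)] We have $\hh_*(M,I_{\lambda^\dagger})=\hh_*(M,E_\lambda)=0$.
\item[(ii)] If $\lambda\neq\mu_f$, then $\hh_*(M,I_\lambda)=\hh_*(M,\cI_\lambda)=0$.
\item[(iii)] The module $\hh_*(M,\cI_{\mu_f}/s)$ has finite length. At tame level $K^p\cap M(\A_f^p)$ it is non-zero in degree $1$.
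\end{itemize}
\end{proposition}
\begin{proof}
Let $h=\mathrm{diag}(p,1)\in\GL_2(F_\p)$. The two characters in the resolution \eqref{eq:I} of $I_{\lambda^\dagger}$ have valuation at most $(-j-2+\bar\jmath)/2<0$ at $h$. So $I_{\lambda^\dagger}$ has no homology, by Proposition~\ref{prop:finite}.

At the origin, each of $\one_\lambda$, $\St_\lambda$ and $E_\lambda$ is the twist by $\nu_p$ of $\Theta\otimes\Sym^j\otimes\Sym^{\bar\jmath}$, for a smooth representation $\Theta$ of $M_p$. The dual of its homology at $\m_\pi$ is the abutment of $\mathrm{Ext}^*_{M_p}(\Theta,\mathcal H^i)$, where $\mathcal H^i$ is the $\pi$-part of the cohomology of the Bianchi tower at $p$, in weight $(j,\bar\jmath)$. By \cite{Har87} and strong multiplicity one, $\mathcal H^i$ vanishes unless $j=\bar\jmath=k$ and $i\in\{1,2\}$, when it is a finite sum of copies of $\pi_p$. Second adjointness gives $\mathrm{Ext}^*(E,\St)=0$. This proves (i). With \eqref{eq:W}--\eqref{eq:blowup} it also proves (ii), and shows that $\hh_0(M,\cI_{\mu_f}/s)=0$.

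Next we show that $\hh_*(M,I_{\mu_f}/s)$ has finite length. Otherwise, by Proposition~\ref{prop:finite}, its support contains a curve through $\m_\pi$ that is finite over a disc in $t$. When $t$ is a large and sufficiently divisible integer, the quotient by the locally polynomial sections has no homology, by the same valuation argument. The eigensystems over $t$ are then classical of non-parallel weight $(k+t,k)$, hence Eisenstein. These points are Zariski dense, so the pseudocharacter that interpolates them \cite[Prop.~7.1.1]{Che04} is reducible at every point. This contradicts the irreducibility of $\rho$.

By \eqref{eq:blowup}, it follows that $\hh_*(M,\cI_{\mu_f}/s)$ is supported on $t=0$. Modulo $t$, the homology is built from the kernel and cokernel of $c_{\log_\sigma}-u\,c_{\ord}$, where
\[
c_\psi:\hh_i(M,\one_{\mu_f}/s)\longrightarrow\hh_{i-1}(M,\Sigma_{\mu_f}/s)
\]
is the connecting map, extended linearly to $L[[u-u_0]]$. These two spaces are finite-dimensional, and $c_{\ord}$ is an isomorphism by (i) and \eqref{eq:comp}. This proves that the length is finite.

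Finally, \eqref{eq:defL} says that $c_{\psi_{u_0}}$ kills $\kappa_f$. By equivariance it kills the whole copy of $\pi^\p$ generated by $\kappa_f$. The degree one $\p$-arithmetic cohomology of $(V_{k,k}\otimes\omega)^\vee$ has no $\pi$-part, since $\St$ has no invariant vector. So $\pi^\p$ embeds in the degree one cohomology of $W(\psi_{u_0})^\vee$. When $p$ splits, recall also that $\pi_{\pb}$ is a quotient of our smooth factor at $\pb$. Hence the fibre of $\cI_{\mu_f}$ at the origin has non-zero $\h_1$ at $\m_\pi$. Since $\hh_0$ vanishes, Nakayama's lemma completes the proof.
\end{proof}

\section{Homology of the boundary}\label{sec:boundary}

In this section $Y$ is one of $I_\mu$, $I_{\mu^\dagger}$, $E_\mu$ and $\cI_\mu$, over the base $A$, $A$, $A_1$ and $R$ respectively. Put $X=\Ind_{P_p}^{G_p}Y$. From now on we write $\h_*(Y)$, $\h^\partial_*(Y)$ and $\h_*^\BM(Y)$ for the homology groups of $X$. Our aim is to prove:

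\begin{theorem}\label{thm:boundary}
\begin{itemize}
\item[(i)] We have $\hh_*^\partial(I_{\mu^\dagger})=\hh_*^\partial(E_\mu)=0$.
\item[(ii)] The module $\hh_*^\partial(I_\mu)$ is killed by $s$.
\item[(iii)] The module $\hh_*^\partial(\cI_\mu)$ has finite length, and $\hh_2^\partial(\cI_\mu)\neq0$.
\end{itemize}
\end{theorem}

\subsection{Reduction to jets}
Call a complex of $\TT$-modules \emph{negligible} if its Koszul complex on some finite subset of $\m$ is acyclic. Such complexes are closed under cones. If two complexes with finitely generated homology are linked by maps with negligible cones, then their completed homology groups agree. To see this, apply derived completion at a large finitely generated subideal of the maximal ideal.

The groups $\h_*(U,-)$ below are defined in Appendix~\ref{app}. Let $X^{>m}\subset X$ be the $P_p$-submodule of sections that vanish to order greater than $m$ at the identity coset.

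\begin{lemma}\label{lem:strata}
The complexes $\cC_B(X)$, $\cC_{P'}(X)$ and $\cC_P(X^{>m})$ are negligible. At most two maximal ideals above $\m$ occur in the homology of $M$: the ideal $\m_\pi$, on which $z$ acts through the coefficients by $\zeta$, and one on which it acts by $\zeta^{-1}$.
\end{lemma}
\begin{proof}
Let $Q=M_QU_Q$ be one of the three parabolics, and $X'$ the coefficient module. By Hochschild--Serre, $\cC_Q(X')$ is built from the $p$-arithmetic homology of $M_Q$, at finitely many tame levels, with coefficients in $\h_*(U_Q,X')$. The algebra $\TT$ acts through the unnormalised Satake transform. As in Corollary~\ref{cor:vanishing}, this homology is built in turn from Tor groups of the completed homology of $M_Q$. So a summand is negligible if $\m$ generates the unit ideal in the completed Hecke algebra acting on it, with $p$ inverted.

For $Q=B$ or $P'$, the Levi has a factor $\mathrm{Res}_{F/\Q}\GL_1$, which acts through a profinite ray class group. If $\m$ did not generate the unit ideal, we would get a continuous character $\xi$ of $G_F$ whose value at each split Frobenius element is an eigenvalue of $r_0$. By Chebotarev, $r_0(g)$ would have the eigenvalue $1$ for every $g$ in the commutator subgroup. This contradicts Lemma~\ref{lem:rho}(iii).

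For $Q=P$, the completed Hecke algebra carries a two-dimensional Galois determinant modulo a nilpotent ideal \cite[Cor.~V.4.4, Rem.~V.4.6]{Sch15}. At a maximal ideal above $\m$, the associated representation must be one of the two summands of $r_0$. The central element $z\in M(\Q)$ acts trivially on homology. Its action through the coefficients is therefore a tame diamond operator, of finite order. Taking determinants shows that this operator has eigenvalues $\zeta$ and $\zeta^{-1}$ at the two ideals. Its other eigenspaces are negligible.

It remains to show that $z-\zeta^{\pm1}$ is bijective on $\h_*(U,X^{>m})$. By Lemma~\ref{lem:devissage}, we may replace $Y$ by one of the principal series $\Ind^M\theta$ listed there. Filter $X^{>m}$ by the $P_p$-orbits on $B_p\backslash G_p$. By Proposition~\ref{prop:cells}, we need
\[
\theta(z')p^{-2i}-\zeta^{\pm1}
\]
to be a unit for each Weyl conjugate $z'$ of $z$ and all $i\geq0$, except that for $z'=z$ only $i>m$ occurs. For $z'=z^{\pm1}$, the first term has negative valuation by \eqref{eq:z}. For the other conjugates, use condition (b) of \S\ref{sec:twist}.
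\end{proof}

The group $U$ acts algebraically on $X/X^{>m}=\bigoplus_{l\leq m}\Sym^l\fu\otimes Y$. So its homology is computed by the Chevalley--Eilenberg complex, whose differential $\partial$ preserves $i+l$ on $\wedge^i\fu\otimes\Sym^l\fu\otimes Y$. On this term $z$ acts by $\delta(z)p^{-2(i+l)}$. By \eqref{eq:z} and Lemma~\ref{lem:strata}, only the part with $i+l=m$ contributes, and only at $\m_\pi$. Thus
\begin{equation}\label{eq:K}
\hh_*^\partial(Y)\cong\bigoplus\hh_*(M,\cK_\bullet),\qquad \cK_i=\wedge^i\fu\otimes\Sym^{m-i}\fu\otimes Y.
\end{equation}
The sum runs over finitely many tame levels, one of which is $K^p\cap M(\A^p_f)$.

\subsection{Kostant's Laplacian}
Up to a character, $\fu$ is the tensor product of the standard representations of the two factors of $M_L$. So each constituent of $\wedge^i\fu\otimes\Sym^{m-i}\fu$ is a twist of $\Sym^l\otimes\Sym^{\bar\jmath}$ with $l\leq m$. Since $j(\mu)=2k+2$ and $\bar\jmath(\mu)=0$, its tensor product with $I_\mu$ is filtered by the modules $I_\lambda$ with $\lambda$ balanced, $\bar\jmath(\lambda)=\bar\jmath$, and
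\[
j(\lambda)=2k+2-l,\quad 2k+4-l,\quad\dots,\quad 2k+2+l.
\]
All these values are at least $k$. The Casimir operator of the first factor therefore separates them at the origin, and the filtration splits. The splitting carries polynomial sections to polynomial sections, and is compatible with \eqref{eq:comp}. So the same decomposition holds for the other three choices of $Y$, with summands $I_{\lambda^\dagger}$, $E_\lambda$ or $\cI_\lambda$. We write $Y_\lambda$ for the summand in each case. Then $\cK=\bigoplus_\lambda\cK^\lambda$ as complexes, where each term of $\cK^\lambda$ is a finite sum of copies of $Y_\lambda$.

\begin{lemma}\label{lem:kostant}
If $\bar\jmath(\lambda)>k$, then $\cK^\lambda$ is acyclic. If $Y=I_\mu$ or $\cI_\mu$, then $\cK^{\mu_f}$ is isomorphic to the complex $[Y_{\mu_f}\xrightarrow{\,s\,}Y_{\mu_f}]$, placed in degrees $2$ and $1$.
\end{lemma}
\begin{proof}
The space $\Sym\fu\otimes Y$ is the $\mathfrak{gl}_4$-module of polynomial sections on $\overline U$. Let $\partial^*:\cK_i\to\cK_{i+1}$ be the differential for the cohomology of $\mathrm{Lie}(\overline U)$. It is the polynomial de Rham differential, so it is exact, as $m>0$. Kostant's identity \cite[Thm.~5.7]{Kos61} expresses $\partial\partial^*+\partial^*\partial$ in terms of Casimir operators; it is formal, and holds for any $\mathfrak{gl}_4$-module. For $Y=I_\mu$ or $\cI_\mu$ it says that, on $\cK^\lambda$,
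\[
\partial\partial^*+\partial^*\partial=\pm\tfrac12\Big(\big\|\mu+\varrho-(0,t,s,s)\big\|^2-\big\|\lambda+\varrho-(0,t,s,s)\big\|^2\Big),
\]
where $\|\cdot\|^2$ is the sum of the squares of the coordinates. For all four choices of $Y$, the value at the origin is
\[
\pm\tfrac14\big(2(k+1)^2-(j(\lambda)+1)^2-(\bar\jmath(\lambda)+1)^2\big).
\]
This is non-zero if $\bar\jmath(\lambda)>k$, which proves the first claim. For $\lambda=\mu_f$, direct substitution shows that the scalar is $\pm ms$.

The value $j(\lambda)=k$ arises only from $l=m$. The part of $\wedge^i\fu\otimes\Sym^{m-i}\fu$ of type $\Sym^m$ for the first factor is
\[
\Sym^m(L^2)\otimes\big(\wedge^i(L^2)\otimes\Sym^{m-i}(L^2)\big).
\]
The bracket contains a twist of $\Sym^k=\Sym^{m-2}$ once if $i=1$ or $2$, and not otherwise. So $\cK^{\mu_f}$ has two terms, each equal to $Y_{\mu_f}$. By exactness $\partial^*$ is an isomorphism between them, and $\partial\partial^*=\pm ms$.
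\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
By \eqref{eq:K} and Lemma~\ref{lem:kostant}, only weights with $j(\lambda)\geq k\geq\bar\jmath(\lambda)$ contribute. Part (i) follows from Proposition~\ref{prop:bianchi}(i). In the other two cases, Proposition~\ref{prop:bianchi}(ii) gives
\[
\hh_i^\partial(Y)\cong\bigoplus\hh_{i-1}(M,Y_{\mu_f}/s).
\]
This proves (ii), and (iii) follows from Proposition~\ref{prop:bianchi}(iii).
\end{proof}

\section{Families on the unitary group}\label{sec:interior}

Keep the four modules $Y$ of \S\ref{sec:boundary}. Over the base, $\TT$ generates a finite algebra of operators on the groups in \eqref{eq:les}. Let $x_0$ be the point given by the origin and $\m$. Let $\cE(Y)$ be the reduced support of $\h_*^\BM(Y)$ in a small affinoid neighbourhood of $x_0$. It is empty if $\hh_*^\BM(Y)=0$.

We take the neighbourhood so small that $\Delta$ is invertible and that, by Theorem~\ref{thm:boundary}, the boundary homology vanishes where $s\neq0$. By Proposition~\ref{prop:finite}, we may also assume that $\cE(I_\mu)$ and $\cE(I_{\mu^\dagger})$ are finite over a polydisc in $(t,s)$, that $\cE(E_\mu)$ is finite over a disc in $s$, and that only $x_0$ can lie over the origin.

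\subsection{Classical points}
Call a point of $\cE(I_\mu)$ or $\cE(I_{\mu^\dagger})$ \emph{classical} if $t,s\in2(q-1)\Z$ and both $t$ and $s-t$ are sufficiently large. Call a point of $\cE(E_\mu)$ classical if $s\in2(q-1)\Z$ is sufficiently large. At such a point $x$, the module $Y_x$ lies in a principal series whose character $\theta=(\theta_1,\theta_2)$ is locally algebraic, of dominant weight $\lambda$ with $\lambda_1>\lambda_2>\lambda_3=\lambda_4$.

\begin{proposition}\label{prop:classical}
\begin{itemize}
\item[(i)] The space $\cE(E_\mu)$ has no classical points. Hence it is finite.
\item[(ii)] Let $x$ be a classical point of $\cE(I_\mu)$ or $\cE(I_{\mu^\dagger})$. Its eigensystem has a semisimple Galois representation $r_x:G_F\to\GL_4(\overline\Q_p)$, de Rham above $p$, with Hodge--Tate weights $i-1-\lambda_i$ at $\sigma$ and $i-1+\lambda_{5-i}$ at $\sbar$, for $1\le i\le 4$. With $p$ viewed in $F_\p^\times$, the numbers
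\[
\varphi_1=\theta_1^\sm(p),\qquad\varphi_2=q\,\theta_2^\sm(p)
\]
are eigenvalues of $\varphi^d$ on $D_{\mathrm{cris}}(r_x|_{G_{F_\p}})$, and $\varphi_2/\varphi_1$ has valuation $d+t$.
\end{itemize}
\end{proposition}
\begin{proof}
The locally algebraic vectors of $\Ind^G\theta$ have a BGG resolution by principal series of weights $w\cdot\lambda$ \cite{Jon11}. The induction of $Y_x$ is resolved by the terms with $w\in\{1,(34)\}$, or, for $E_\mu$, with $w$ in the Weyl group of $M_L$. For any other $w$, the weight $\lambda-w\cdot\lambda$ is a sum of simple roots with at least one large coefficient. Since $|\theta(h)|$ is independent of $x$, these terms have no homology, by Proposition~\ref{prop:finite}. So we may replace the coefficients by their locally algebraic vectors.

The boundary homology vanishes at $x$, and $\Delta(x)\neq0$. So $x$ comes from interior cohomology in degree $4$. It therefore belongs to a discrete automorphic representation $\Pi$ of $G$, and $\Pi_p$ is a quotient of the smooth induction of $\theta^\sm$. Only one positive root is orthogonal to $\lambda$. By \cite{VZ84}, the non-tempered cohomological representations of this weight contribute only to degrees $3$ and $5$. So $\Pi_\infty$ is a discrete series, and $\Pi$ is cuspidal \cite{Wal84}.

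By condition (a) of \S\ref{sec:twist}, smooth induction from $P_p$ is an equivalence on representations with this cuspidal support; see \cite{BZ77} for $p$ split and \cite{Lus89} for $p$ inert. So $\Pi_p$ is induced from an irreducible quotient $\Theta$ of the smooth principal series of $M_p$. In case (i), $\Theta_\p$ is an unramified character. In case (ii) it is an irreducible unramified principal series, because $(\theta_2^\sm/\theta_1^\sm)(p)$ has large valuation $t$. In particular, $\Pi_p$ is unramified if $p$ is inert.

By \cite[Thm.~A.1]{Shi14}, applied as in the proof of \cite[Thm.~2.3.3]{ACC}, $\Pi$ has a base change to $\GL_4/F$. It is an isobaric sum of conjugate self-dual discrete representations. It agrees with local base change at split primes and at inert primes where $\Pi$ is unramified, and hence at $p$. Since $\Delta(x)\ne0$, its summands are cuspidal, so it is generic at $\p$. This is impossible if $\Theta_\p$ is a character, which proves (i). Part (ii) follows from local-global compatibility at $p$ for regular algebraic polarisable cuspidal representations \cite{Car14}, applied to twists of the summands.
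\end{proof}

Let $Z$ be a two-dimensional irreducible component of $\cE(I_\mu)$ or $\cE(I_{\mu^\dagger})$. It surjects onto the $(t,s)$-polydisc, so it contains $x_0$ and its classical points are Zariski dense. By \cite[Prop.~7.1.1]{Che04}, the $r_x$ interpolate to a continuous pseudocharacter on $Z$. This gives a semisimple $r_x$ at every point, and $r_{x_0}=r_0$.

Write $\cR$ for the Robba ring of $F_\p$, and $D(r)$ for the $(\varphi,\Gamma)$-module of $r|_{G_{F_\p}}$. For semistable objects we identify morphisms of $(\varphi,\Gamma)$-modules with morphisms of filtered $(\varphi,N)$-modules \cite{Ber08}.

\begin{lemma}\label{lem:closed}
Let $Z$ be an irreducible reduced affinoid carrying a continuous pseudocharacter of $G_F$ and a $(\varphi,\Gamma)$-module $\cD$. If $\Hom(\cD_x,D(r_x))\neq0$ for a Zariski dense set of $x\in Z$, then this holds for all $x\in Z$.
\end{lemma}
\begin{proof}
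By \cite[Lem.~7.8.11]{BC09}, after a finite cover and a blow-up the pseudocharacter comes from a locally free representation. Its fibres are semisimple over a dense Zariski open set. The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex that commutes with base change \cite[\S4.4]{KPX}. So the locus where a non-zero map exists is closed. Its image in $Z$ is closed and dense, hence everything. Finally, a non-zero map to a fibre gives a non-zero map to its semisimplification.
\end{proof}

\subsection{Existence of the family}
We use the acyclicity lemma in the following form. If a bounded complex of finite free modules over a regular local ring of dimension $n$ lies in degrees at most $i_0$, and has homology of finite length, then its homology vanishes in degrees greater than $i_0-n$.

By Corollary~\ref{cor:vanishing} for the fibre at the origin, $\hh_*^\BM(Y)$ is computed by a complex of finite free modules in degrees at most $4+e$. So if $\mathfrak q$ is a minimal prime of its support in the completed base ring, then
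\begin{equation}\label{eq:depth}
\hh_i^\BM(Y)_{\mathfrak q}=0\qquad\text{for }i>4+e-\mathrm{ht}(\mathfrak q).
\end{equation}
If the boundary homology vanishes at $\mathfrak q$, then these groups also vanish for $i<4$, by \eqref{eq:les} and Corollary~\ref{cor:vanishing}. Hence
\begin{equation}\label{eq:height}
\hh_*^\partial(Y)_{\mathfrak q}=0\quad\Longrightarrow\quad\mathrm{ht}(\mathfrak q)\leq e.
\end{equation}

\begin{lemma}\label{lem:vertical}
The locus $t=0$ in $\cE(\cI_\mu)$ has dimension at most $1$ at $x_0$.
\end{lemma}
\begin{proof}
We first show that $\hh_*^\BM(I_{\mu^\dagger})=0$. Otherwise, Theorem~\ref{thm:boundary}(i) and \eqref{eq:height} give a two-dimensional component $Z$ of $\cE(I_{\mu^\dagger})$. Let $\vartheta$ be the first entry of $\delta[\mu^\dagger]$, restricted to $F_\p^\times$. At a classical point, $\cR(\vartheta)$ is crystalline with eigenvalue $\varphi_1$, and its weight at each embedding is the smallest weight of $r_x$. So it has a non-zero map to $D(r_x)$. By Lemma~\ref{lem:closed}, the same holds at $x_0$.

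At $x_0$ the eigenvalue is $\omega\nu_p^\sm(p)$, and the weight at $\sigma$ is $2k+3$. By condition (a), this eigenvalue does not occur in the second summand of $r_0$. So the map lands in $D(\rho\nu)$, and shows that $D_1$ is the Hodge line at $\sigma$. This contradicts Lemma~\ref{lem:rho}(i).

By \eqref{eq:comp} and Proposition~\ref{prop:classical}(i), $\hh_*^\BM(W_\mu(\ord))$ now has finite length. The connecting maps
\[
c_\psi:\hh_i^\BM(\one_\mu)\longrightarrow\hh_{i-1}^\BM(\Sigma_\mu)
\]
are maps of finite $L[[s]]$-modules, by Proposition~\ref{prop:finite} and Lemma~\ref{lem:devissage}. We have just seen that $c_{\ord}$ is an isomorphism after inverting $s$. So $c_{\log_\sigma}-u\,c_{\ord}$ has torsion kernel and cokernel over $L[[s,u-u_0]]$. By \eqref{eq:blowup}, this is the claim.
\end{proof}

\begin{theorem}\label{thm:family}
The space $\cE(\cI_\mu)$ has an irreducible component $\widetilde Z$ through $x_0$ on which $t$ is not identically zero, and which maps to a two-dimensional component $Z$ of $\cE(I_\mu)$.
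\end{theorem}
\begin{proof}
We have $\hh_2(\cI_\mu)=0$ by Corollary~\ref{cor:vanishing}, and $\hh_2^\partial(\cI_\mu)\neq0$ by Theorem~\ref{thm:boundary}. So $\hh_3^\BM(\cI_\mu)\neq0$, by \eqref{eq:les}. Since $\dim R=e+2$, it follows from \eqref{eq:depth} that the maximal ideal is not a minimal prime of the support.

The boundary homology has finite length, so \eqref{eq:height} applies to every minimal prime. We obtain a component $\widetilde Z$ through $x_0$ of dimension at least $2$. By Lemma~\ref{lem:vertical}, it is not contained in $t=0$. Away from $t=0$, the map $\mathrm{Sp}\,R\to\mathrm{Sp}\,A$ is an open immersion, and $\cI_\mu$ agrees with $I_\mu$. So $\widetilde Z$ maps into a component of $\cE(I_\mu)$ of dimension at least $2$, and hence exactly $2$.
\end{proof}

\section{Filtered $(\varphi,N)$-modules}\label{sec:galois}

Let $\beta=\sbar$ if $p$ is inert, and $\beta=1$ if $p$ splits. Define characters of $F_\p^\times$ by
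\[
\vartheta_1=\delta_1\beta,\qquad\vartheta_2=\delta_2\epsilon^{-1}\beta,\qquad\eta=\vartheta_1/\vartheta_2=\epsilon\,\sigma^{2k+2}\exp(t\log_\sigma-b\ord).
\]
A class $y\in\h^1(\cR(\eta))$ defines an extension
\[
0\to\cR(\vartheta_1)\to\cD(y)\to\cR(\vartheta_2)\to0.
\]

\subsection{Maps into the family}
\begin{lemma}\label{lem:maps}
Let $x$ be a point of the component $Z$ of Theorem~\ref{thm:family}, with $t(x)\neq0$. Then $\Hom(\cD(y),D(r_x))\neq0$ for every $y\in\h^1(\cR(\eta_x))$.
\end{lemma}
\begin{proof}
Suppose first that $x$ is classical, of weight $\lambda$. The weights of $\vartheta_1$ and $\vartheta_2$ are strictly increasing at each embedding, so $\cD(y)$ is semistable. Its eigenvalues are $\varphi_1$ and $\varphi_2\neq q\varphi_1$, so it is crystalline. By Proposition~\ref{prop:classical}, the space of maps of $\varphi$-modules
\[
D_{\mathrm{cris}}(\cD(y))\longrightarrow D_{\mathrm{cris}}(r_x|_{G_{F_\p}})
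\]
has dimension at least $2$. At $\sigma$, the weights of the source are the two smallest weights of $r_x$. Preserving the filtration there means sending a line into a hyperplane, which is one linear condition. If $p$ is inert, the weights of the source at $\sbar$ are $\lambda_4-1$ and $\lambda_4$, and the smallest weight of $r_x$ is $\lambda_4$. So there is no further condition, and a non-zero filtered map exists.

By Lemma~\ref{lem:closed}, the conclusion now holds at every $x\in Z$ for all classes specialised from $\h^1(\cR_Z(\eta))$. Suppose that $t(x)\neq0$. Then $\eta_x\epsilon^{-1}$ is not algebraic, since its weight is $2k+2+t$ and its value at $p$ has valuation $2k+2$. So $\h^2(\cR(\eta_x))=0$ \cite[Prop.~6.2.8]{KPX}. By base change, every class at $x$ is such a specialisation.
\end{proof}

\subsection{A family on the blow-up}
\begin{lemma}\label{lem:universal}
After shrinking $R$, there is a class $y\in\h^1(\cR_R(\eta))$ such that the fibre $\cD_0$ of $\cD(y)$ at the origin is semistable, has $N\neq0$, and has Fontaine--Mazur invariant $u_0$ at $\sigma$.
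\end{lemma}
\begin{proof}
Over $R$ we have $\eta=\eta_0\exp(t\psi_u)$, where $\eta_0=\epsilon\sigma^{2k+2}$. The inclusion $\cR(\eta_0)\subset\cR(\epsilon)$ induces an isomorphism on cohomology \cite[Prop.~6.2.8]{KPX}. Pushing out along it changes neither the $(\varphi,N)$-module nor the Hodge lines of an extension. So Kummer theory identifies $\h^1(\cR(\eta_0))$ with $F_\p^\times\widehat\otimes L$, and cup product with $\psi$ sends $y_0$ to $\pm\psi(y_0)\in\h^2=L$. As for a Tate curve, the extension attached to $y_0$ has $N\ne0$ exactly when $\ord(y_0)\neq0$, and its invariant at $\sigma$ is then $\log_\sigma(y_0)/\ord(y_0)$. Choose $y_0$ with $\ord(y_0)=1$ and $\log_\sigma(y_0)=u_0$.

Near the origin, the cohomology of $\cR_R(\eta)$ is computed by a map $g:R^{d+1}\to R$, placed in degrees $1$ and $2$. Since $\eta$ is constant modulo $t$, we have $g=tg'$. At the origin $g'$ is the Bockstein map, which is cup product with $\psi_{u_0}$. This map is surjective and kills $y_0$. So $y_0$ lifts to $\ker g'=\ker g$.
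\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pull back to $\widetilde Z$ the pseudocharacter on $Z$ and the module $\cD(y)$ of Lemma~\ref{lem:universal}. By Lemma~\ref{lem:maps}, there is a non-zero map $\cD(y)_x\to D(r_x)$ wherever $t(x)\neq0$. These points are Zariski dense in $\widetilde Z$. So Lemma~\ref{lem:closed} gives a non-zero map $\cD_0\to D(r_0)$.

The eigenvalues of $\varphi^d$ on $D_{\mathrm{st}}(\cD_0)$ are those of $\rho\nu$. By condition (a) of \S\ref{sec:twist}, they do not occur in the other summand of $r_0$. We therefore have a non-zero morphism of filtered $(\varphi,N)$-modules
\[
\iota:D_{\mathrm{st}}(\cD_0)\longrightarrow D_{\mathrm{st}}(\rho\nu|_{G_{F_\p}}).
\]
At $\sigma$, the source has weights $\{0,2k+3\}$ and the target has weights $\{k+2,2k+3\}$. The larger weights agree, so $\iota$ sends the Hodge line into the Hodge line.

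Suppose that $N\neq0$ on $\mathbb D_f$. Then $\iota$ is bijective, because it commutes with $\varphi$ and $N$. So the two modules have the same invariant at $\sigma$. Twisting by a crystalline character does not change this invariant, and hence
\[
\cL_\FM^\sigma=u_0=\cL_\p^\sigma.
\]
This proves (ii).

Suppose instead that $N=0$. Then $\iota$ kills the image of $N$ on the source, and maps the quotient onto the twist of $D_2$. The Hodge line of the source surjects onto this quotient. So $D_2$ is the Hodge line of $\rho$ at $\sigma$. The embedding $\sigma$ was arbitrary, and Lemma~\ref{lem:rho}(ii) gives (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}(i) we have $N\neq0$. A rank two monodromy module is determined by the jumps of its filtration, the eigenvalue of $\varphi^d$ on $\ker N$, and its $\cL$-invariants. For $\mathbf D_f$ these are $\{0,k+1\}$, the $U_\p$-eigenvalue\footnote{For inert $p$, we normalise the Frobenius of \cite[\S4.1]{VW21} so that $\varphi^2$ acts on $\ker N$ as $U_\p$. This does not affect the quotient by the filtration, where the Abel--Jacobi map takes its values.} $\omega(p)q^{k/2}$, and the $\cL_\p^\sigma$. They agree with those of $\mathbb D_f$, by \cite[Thm.~1.2.1]{AHTW} and Theorem~\ref{thm:main}(ii). This proves (i). Part (ii) follows because the invariant of \cite{BW19} equals $\sum_\sigma\cL_\p^\sigma$ \cite[Cor.~3.17]{VW21}.
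\end{proof}

\appendix
\section{Homology of $U$}\label{app}

We prove the estimate used in Lemma~\ref{lem:strata}. For a locally analytic representation $X$ of $P_p$, put $U_r=p^{-r}U(\Z_p)$ and
\[
\h_*(U,X)=\varinjlim_r\mathrm{Tor}_*^{\Z_p[[U_r]]}(\Z_p,X).
\]
Each term is computed by the Koszul complex on a basis of $U_r$. So this is also the homology of any $p$-arithmetic subgroup of $U(\Q)$. The definition for other unipotent groups is similar.

Let $X=\Ind^G\theta$ over an affinoid algebra. For a Weyl element $w$, let $X_w$ be the space of compactly supported germs of sections along the orbit $C_w=B_p\backslash B_pwP_p$. These are the graded pieces of a finite $P_p$-stable filtration of $X$. Let $X_w^{\geq n}$ be the subspace of germs that vanish to order at least $n$ along $C_w$.

\begin{proposition}\label{prop:cells}
Let $\gamma\in L^\times$, and suppose that $\theta(wzw^{-1})p^{-2i}-\gamma$ is a unit for all $i\geq n$. Then $z-\gamma$ is bijective on $\h_*(U,X_w^{\geq n})$.
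\end{proposition}
\begin{proof}
Conjugate the upper unipotent subgroup by $w^{-1}$, and let $\overline U_w$, $M_w$ and $U_w$ be its intersections with $\overline U_p$, $M_p$ and $U_p$. The map $(\bar v,g,v)\mapsto B_pw\bar vgv$ is a chart on $\overline U_w\times M_w\times U_w$, in which $C_w$ is given by $\bar v=1$.

The projection $C_w\to B_p\backslash B_pwM_p$ is invariant under $U_p$ and $z$. Partition its target into small compact open sets, and translate by $M_p$. This reduces us to germs along $\Omega\times U_w$, where $\Omega\subset M_w\cap M(\Z_p)$ is compact open. As a $U_w$-module, this space is $C_c^{\mathrm{la}}(U_w,\mathcal G)$, where $\mathcal G$ is the space of germs along $\{1\}\times\Omega$ in $\overline U_w\times\Omega$.

By Mahler expansions, the difference operator on locally analytic functions on $\Z_p$ is surjective, with kernel the constants. So the $U_w$-homology is concentrated in degree $\dim U_w$. It is $\mathcal G$, viewed as the space of $U_w$-invariant germs. By Hochschild--Serre, we are left with $\h_*(U/U_w,\mathcal G^{\geq n})$, where
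\[
(z^{-1}\phi)(\bar v,g)=\theta(wzw^{-1})^{-1}\phi(p^2\bar v,g).
\]

The group $U_p$ acts trivially on $\mathcal G^{\geq i}/\mathcal G^{\geq i+1}$, because $\fu$ shifts the eigenvalues of $z$ by $p^{-2}$. So $z$ acts on the degree $l$ homology of this quotient by $\theta(wzw^{-1})p^{-2(i+l)}$. By hypothesis, $z-\gamma$ is bijective there for $i\geq n$. It therefore suffices to treat $\mathcal G^{\geq i}$ for one large $i$.

For large $r$, let $\mathcal G_r\subset\mathcal G$ be the Banach module of functions on $p^{2r}\overline U_w(\Z_p)\times\Omega$ that are rigid analytic on each congruence class modulo $p^r$ in $\Omega$. These modules exhaust $\mathcal G$. The condition is that of analyticity for the group
\[
p^{2r}\overline U(\Z_p)\cdot\ker\big(M(\Z_p)\to M(\Z/p^r)\big)\cdot U(\Z_p),
\]
which is normalised by $U_r$. So $U_r$ acts on $\mathcal G_r$ by isometries. The operator $z^{-1}$ preserves $\mathcal G_r^{\geq i}$, with norm at most $\|\theta(wzw^{-1})^{-1}\|\,p^{-2i}$, and it conjugates $U_r$ into itself. It therefore lifts to the Koszul complex of the image of $U_r$ in $U_p/U_w$, with the same bound on its norm. For $i$ large, independently of $r$, a geometric series inverts $1-\gamma z^{-1}$. Passing to the limit over $r$ completes the proof.
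\end{proof}

\end{document}
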